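\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{{\R^d}}
\newcommand{\Sd}{{\mathbb{S}^{d-1}}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Convexity of level sets of Riesz equilibrium potentials\footnote{MSC2020: 31B15, 35R11 (primary); 52A40, 60G52 (secondary). Key words and phrases: fractional Laplacian, equilibrium potential, quasi-concavity, Minkowski sum.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
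\maketitle

\begin{abstract}
We prove that the equilibrium potential of a convex body for the fractional Laplacian of any order $0<\alpha<2$ has convex level sets with positive curvature. Convexity comes from a pointwise inequality for Minkowski sums of arbitrary compact sets.
\end{abstract}

\section{Introduction and main results}

Let $d\ge2$ and $0<\alpha<2$. The Riesz potential of a measure $\mu\ge 0$ on $\Rd$ is
\[
G\mu(x)=\int|x-\xi|^{\alpha-d}\mu(d\xi).
\]
The capacity $\Capa K$ of a nonempty compact set $K$ is the reciprocal of the least energy $\int G\mu\,d\mu$ of a probability measure on $K$. The equilibrium measure $\mu_K$ is the minimizer multiplied by $\Capa K$, and $\mu_K=0$ if $\Capa K=0$. We study the equilibrium potential
\[
u_K=1\quad\text{on }K,\qquad u_K=G\mu_K\quad\text{on }K^c.
\]
It solves $\Delta^{\alpha/2}u_K=0$ on $K^c$ and vanishes at infinity \cite{La}. Its value at $x$ is the probability that the isotropic $\alpha$-stable process started at $x$ ever visits $K$.

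For the Newtonian kernel, the level sets of the potential of a convex body are convex by theorems of Gabriel \cite{Ga} and Lewis \cite{Le}, and their curvatures are positive, see \cite{Ko}. Borell \cite{Bor} extended the argument to a comparison of three potentials and obtained the Brunn--Minkowski inequality for capacity; see also \cite{CoS}, and \cite{Ak} for nonconvex sets. Novaga and Ruffini \cite{NR} transferred the convexity and the inequality to $\alpha=1$. Recently Clark and Laugesen \cite[Section~4]{CL} proved the comparison for $0<\alpha\le1$, which gives convexity for those orders. They apply Borell's method to the Caffarelli--Silvestre extension \cite{CS}. Its equation contains the drift $(1-\alpha)t^{-1}\partial_t$, and the method needs $1-\alpha\ge0$.

For $1<\alpha<2$ the convexity of the level sets has, to our knowledge, remained open. Even the inequality for capacities, which reflects only the behaviour of potentials at infinity, is stated for these orders as \cite[Conjecture~3]{CL}, see also \cite{HHWZ}. Starshapedness is available for all $\alpha$ \cite{JKS}, but convexity cannot be inferred from the classical case. For instance, the fractional torsion function of a convex domain is power concave \cite{Ku,LSZ}, whereas the ground state need not be log-concave \cite{DFGP}. We settle the problem for all orders.

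\begin{theorem}\label{thm:sum}
If $K_0,K_1\subset\Rd$ are nonempty and compact, then
\[
u_{K_0+K_1}(x_0+x_1)\ge\min\{u_{K_0}(x_0),u_{K_1}(x_1)\},\qquad x_0,x_1\in\Rd.
\]
\end{theorem}

For a symmetric matrix $H$ we write $H(a,b)=a\cdot Hb$ and $H[a]=H(a,a)$.

\begin{theorem}\label{thm:convex}
Let $K\subset\Rd$ be compact and convex, with $\Capa K>0$. Then $\{u_K>t\}$ is convex for every $t$. Moreover, for $x\notin K$ we have $\nabla u_K(x)\ne0$ and
\[
D^2u_K(x)[e]<0\qquad\text{if } e\neq0 \text{ and } e\cdot\nabla u_K(x)=0.
\]
Thus all principal curvatures of the surfaces $\{u_K=t\}$, $0<t<1$, are positive.
\end{theorem}

The proofs are in Sections~\ref{sec:sum} and~\ref{sec:convex}. Sending $x_0$ and $x_1$ to infinity in Theorem~\ref{thm:sum} gives, as a by-product, the inequality conjectured in \cite{CL}:
\begin{equation}\label{eq:BM}
\Capa(K_0+K_1)^{1/(d-\alpha)}\ge(\Capa K_0)^{1/(d-\alpha)}+(\Capa K_1)^{1/(d-\alpha)}.
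\end{equation}
The next two consequences depend on the level sets close to $K$. Recall from \cite[Theorem~3.2]{BB} that the complement of a closed convex cone $C\ne\Rd$ with nonempty interior has a Martin kernel $M$ with pole at infinity. This function is continuous, positive and $\alpha$-harmonic on $C^c$, zero on $C$, and homogeneous of a degree $\beta\in(0,\alpha)$.

\begin{corollary}\label{cor}
{\rm(i)} In the interior of a convex body $K$, the measure $\mu_K$ has a density $\rho$, and $\rho^{-1/\alpha}$ is concave.
{\rm(ii)} For $C$ and $M$ as above, $M^{1/\beta}$ is convex on $\Rd$.
\end{corollary}

The proof runs along the following lines. Small orders reduce to $1\le\alpha<2$ by adding a dimension. For these orders we average the Caffarelli--Silvestre extension of $u_K$ in the vertical variable, by a Sonine-type integral, so as to remove the drift. The result is a function $w(x,y)$ which is harmonic in the classical sense for $x\notin K$ and satisfies $w(x,y)/y\to u_K(x)$ as $y\to0$. The price is a source spread over the whole cylinder $K\times(0,\infty)$. However, $w$ is also an average of $u_K$ along rays, and the weight is decreasing because $\alpha\ge1$. So the one-dimensional Brunn--Minkowski inequality controls $w$ in the cylinder.

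Outside the cylinders we compare three such functions by means of $w_0(z_0)+w_1(z_1)-w(z_0+z_1)$. This expression does take positive values, so we look at its mountain pass instead of its maximum. The Hessian at a mountain pass has at most one positive eigenvalue (cf.\ \cite{Ho}), while harmonicity, after a small perturbation, forces two. The same argument shows that for convex $K$ the Hessian of $w$ has at most one positive eigenvalue off the cylinder, which leads to positive curvature. Harmonic functions with this signature were studied by Lewy \cite{Lw} and by Gleason and Wolff \cite{GW}, and Kulczycki \cite{Ku} used them for $\Delta^{1/2}$. The similarities in the proof of Lemma~\ref{lem:alg} are akin to those in the two-point maximum principle of Rosay and Rudin \cite{RR}.

Section~\ref{sec:main} contains the construction of $w$, the mountain pass argument and the proofs of both theorems. The computations, two local lemmas and the proofs of \eqref{eq:BM} and Corollary~\ref{cor} are deferred to Section~\ref{sec:tech}.

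Two questions are left open. We do not know whether the Caffarelli--Silvestre extension itself has convex level sets when $1<\alpha<2$. Also, Theorem~\ref{thm:sum} makes sense for hitting probabilities of anisotropic stable processes, for which we have no substitute for $w$.

\section{Harmonic lifts and a mountain pass}\label{sec:main}

\subsection{Reduction and approximation}\label{sec:approx}

If $0<\alpha<1$, then the Riesz kernel of order $\alpha+1$ in $\R^{d+1}$ restricts to that of order $\alpha$ in $\Rd$. Hence $u_K(x)$ is the value at $(x,0)$ of the equilibrium potential of $K\times\{0\}$ of order $\alpha+1$. The latter is even in the last variable, so its gradient at $(x,0)$, $x\notin K$, is $(\nabla u_K(x),0)$. Both theorems for $(d,\alpha)$ therefore follow from those for $(d+1,\alpha+1)$. \emph{Until Section~\ref{sec:cor} we assume that $1\le\alpha<2$.}

Let $K^\delta=\{x:\dist(x,K)\le\delta\}$. We use the following standard facts, for which see \cite[Chapters I and II]{La} and \cite[Section~3]{CL}.
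\begin{itemize}
\item $G\mu_K\le1$ everywhere, $G\mu_K=u_K$ almost everywhere, and $u_{rK}(rx)=u_K(x)$ for $r>0$.
\item For $\delta>0$ the function $u_{K^\delta}$ is continuous and equals $G\mu_{K^\delta}$ everywhere. As $\delta\to0$, it converges to $u_K$ locally uniformly on $K^c$.
\item (Domination principle.) If $G\mu\ge1$ on $K$, then $G\mu\ge u_K$ on $\Rd$.
\end{itemize}

Given nonempty compact $K_0,K_1$ and $\delta>0$, we put
\begin{equation}\label{eq:approx}
F_i=K_i^\delta,\qquad u_i=u_{F_i}\quad(i=0,1),\qquad u=\eta_\delta*u_{(K_0+K_1)^{4\delta}},
\end{equation}
where $\eta_\delta$ is a smooth probability density supported in $B(0,\delta)$. Then $u$ is the potential of a smooth compactly supported density, $u\le1$, and $u=1$ on $(F_0+F_1)^\delta$. Furthermore,
\begin{equation}\label{eq:limit}
u_i\ge u_{K_i},\qquad\text{and}\qquad u\to u_{K_0+K_1}\ \text{ pointwise as }\delta\to0.
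\end{equation}
Our aim is to show that the defect
\[
m=\sup_{x_0,x_1\in\Rd}\big[\min\{u_0(x_0),u_1(x_1)\}-u(x_0+x_1)\big]\ge0
\]
is zero.

\subsection{Harmonic lift}

Let $\mu$ be a finite measure with compact support and $v=G\mu\le1$. The Caffarelli--Silvestre extension of $v$ is
\[
V(x,t)=\int(|x-\xi|^2+t^2)^{(\alpha-d)/2}\mu(d\xi).
\]
Let $j$ be the probability density on $(0,1)$ proportional to $\tau^{1-\alpha}(1-\tau^2)^{(\alpha-1)/2}$. We define the \emph{lift} of $v$ by
\begin{equation}\label{eq:lift}
w(x,y)=y\int_0^1V(x,y\tau)j(\tau)\,d\tau,\qquad x\in\Rd,\ y\in\R.
\end{equation}
It is odd in $y$. For $t>0$ the function $V$ is nonincreasing in $t$ and bounded by $\min\{1,\mu(\Rd)t^{\alpha-d}\}$. Therefore $w(x,y)/y$ is nonincreasing in $y>0$, and
\begin{equation}\label{eq:ends}
\lim_{y\to0^+}\frac{w(x,y)}y=v(x),\qquad \lim_{y\to\infty}\sup_{x}\frac{w(x,y)}y=0.
\end{equation}

\begin{lemma}\label{lem:harm}
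The lift is harmonic in $(\Rd\setminus\supp\mu)\times\R$. If $\mu$ has a smooth density, then $w$ is $C^2$ and $\Delta w\le0$ in $\Rd\times(0,\infty)$.
\end{lemma}

Let $\sigma$ be the uniform probability measure on $\Sd$.

\begin{lemma}\label{lem:rep}
There is a measure $\nu\ge0$ on $(0,\infty)$, depending only on $d$ and $\alpha$, such that $\int a\,\nu(da)=1$ and
\begin{equation}\label{eq:rep}
w(x,y)=\int_0^\infty\int_\Sd\int_0^{ay}v(x+r\theta)\,dr\,\sigma(d\theta)\,\nu(da),\qquad x\in\Rd,\ y\ge0.
\end{equation}
\end{lemma}

\noindent
Both lemmas are proved in Section~\ref{sec:tech}. By \eqref{eq:rep}, for $y\ge0$ the lift is nonnegative, nondecreasing in $y$ and monotone in $v$. It is continuous if $v$ is continuous.

\subsection{Main estimates}

From now on $w_0,w_1,w$ are the lifts of the functions $u_0,u_1,u$ in \eqref{eq:approx}. We work in
\[
X=\big(\Rd\times[0,\infty)\big)^2,
\]
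denote its points by $\zeta=(z_0,z_1)$, where $z_i=(x_i,y_i)$, and write $y=y_0+y_1$. Since $w_i(z_i)\le w_i(x_i,y)$, it follows from \eqref{eq:ends} that
\begin{equation}\label{eq:sublin}
w_0(z_0)+w_1(z_1)=o(y)\qquad\text{as }y\to\infty,\text{ uniformly on }X.
\end{equation}

\begin{lemma}\label{lem:ray}
There is $m_1\in[0,m]$, with $m_1<m$ if $m>0$, such that
\[
w_0(z_0)+w_1(z_1)-w(z_0+z_1)\le m_1y\qquad\text{if }\zeta\in X,\ x_0\in F_0,\ x_1\in F_1.
\]
\end{lemma}

\begin{proof}
We use the level set argument of Henstock and Macbeath \cite{HM}. Fix $\theta\in\Sd$ and $a>0$, and let $x=x_0+x_1$. For $0<t<1$ the sets
\[
E_i=\{r\in[0,ay_i]:u_i(x_i+r\theta)\ge t\}
\]
are compact and contain $0$, so $|E_0|+|E_1|\le|E_0+E_1|$. By the definition of $m$,
\[
E_0+E_1\subset\{r\in[0,ay]:u(x+r\theta)+m\ge t\}.
\]
We integrate in $t$ and recall that $u(x+r\theta)=1$ for $0\le r\le\delta$. This gives
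\[
\sum_{i=0,1}\int_0^{ay_i}u_i(x_i+r\theta)\,dr\le\int_0^{ay}\min\{u(x+r\theta)+m,1\}\,dr\le\int_0^{ay}u(x+r\theta)\,dr+m(ay-\delta)_+.
\]
By \eqref{eq:rep}, the left-hand side in the lemma is at most $m\chi(y)y$ for $y>0$, where $\chi(y)=\int(a-\delta/y)_+\,\nu(da)$. This function is nondecreasing and less than $1$. If $m=0$, we take $m_1=0$. Otherwise \eqref{eq:sublin} gives $Y>0$ such that $w_0(z_0)+w_1(z_1)\le my/2$ for $y\ge Y$, and we take $m_1=m\max\{1/2,\chi(Y)\}$.
\end{proof}

Off the cylinders we rely on the following algebraic fact.

\begin{lemma}\label{lem:alg}
Let $n\ge2$ and let $H_0,H_1,H_2$ be symmetric $n\times n$ matrices with $\tr H_0>0$, $\tr H_1>0$ and $\tr H_2\ge0$. Then the quadratic form
\[
Q(a,b)=H_0[a]+H_1[b]+H_2[a+b],\qquad a,b\in\R^n,
\]
has at least two positive eigenvalues.
\end{lemma}

\begin{proof}
Otherwise $Q\le0$ on a hyperplane $\{p\cdot a+q\cdot b=0\}$. We identify a plane containing $p$ and $q$ isometrically with $\mathbb C$, and we let $e_3,\dots,e_n$ be an orthonormal basis of its orthogonal complement. Choose $\lambda_0,\lambda_1\in\mathbb C$, not both zero, with $\bar p\lambda_0+\bar q\lambda_1=0$. The vectors
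\[
(\lambda_0,\lambda_1),\quad(i\lambda_0,i\lambda_1),\quad
\big((\operatorname{Re}\lambda_0)e_k,(\operatorname{Re}\lambda_1)e_k\big),\quad
\big((\operatorname{Im}\lambda_0)e_k,(\operatorname{Im}\lambda_1)e_k\big),\qquad 3\le k\le n,
\]
all lie in the hyperplane. The values of $Q$ at these vectors add up to
\[
|\lambda_0|^2\tr H_0+|\lambda_1|^2\tr H_1+|\lambda_0+\lambda_1|^2\tr H_2>0,
\]
a contradiction.
\end{proof}

Two positive eigenvalues prevent components of a superlevel set from touching.

\begin{lemma}\label{lem:local}
Let $\Phi$ be $C^2$ near $\zeta\in\R^n$, let $\Phi(\zeta)=0$, and let $D^2\Phi(\zeta)$ have at least two positive eigenvalues. Then $\zeta$ is in the closure of $\{\Phi>0\}$, and all points of $\{\Phi>0\}$ sufficiently close to $\zeta$ lie in one component of this set.
\end{lemma}

\noindent
We postpone the proof to Section~\ref{sec:tech}.

We now fix $c_0>m_1$ and $\ve>0$. For $c\in\R$ we define a continuous function on $X$ by
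\[
\Psi_c(\zeta)=w_0(z_0)+w_1(z_1)-w(z_0+z_1)-\ve\sqrt{y_0}-\ve\sqrt{y_1}-cy.
\]
We also need the following subsets of $\Rd\times[0,\infty)$:
\[
L_i=\{(x,s):s\le\ve^2/8\ \text{ or }\ u_i(x)\le c_0/2\},\qquad
L_i'=\{(x,s):s<\ve^2/4\ \text{ or }\ u_i(x)<c_0\}.
\]
The set $L_i'$ is a relatively open neighborhood of $L_i$, and it is preserved by decreasing $s$. The function $w_i(x,s)-u_i(x)s=-s[u_i(x)-w_i(x,s)/s]$ is nonincreasing in $s$. In $L_i'$ we have $u_i(x)<c_0+\ve/(2\sqrt s)$ for $s>0$. Consequently,
\begin{equation}\label{eq:low}
w_i(x,s)-\ve\sqrt s-c_0s\quad\text{is nonpositive and strictly decreasing in $s$ on }L_i'.
\end{equation}
The two ends of our paths will lie in the closed sets
\[
S_0=\{\zeta\in X:x_0\in F_0\text{ or }z_1\in L_1\},\qquad
S_1=\{\zeta\in X:x_1\in F_1\text{ or }z_0\in L_0\}.
\]

\begin{lemma}\label{lem:three}
{\rm(a)} $\Psi_{c_0}\le0$ on $S_0\cap S_1$.

{\rm(b)} The closure $Z$ of $\{\Psi_{c_0}>0\}\setminus(S_0\cup S_1)$ is compact, and $y_0,y_1\ge\ve^2/8$ on $Z$.

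{\rm(c)} On $X\setminus(S_0\cup S_1)$ each $\Psi_c$ is $C^2$ and its Hessian has at least two positive eigenvalues.
\end{lemma}

\begin{proof}
(a) If $x_0\in F_0$ and $x_1\in F_1$, we use Lemma~\ref{lem:ray}. If $z_0\in L_0$ and $z_1\in L_1$, we use \eqref{eq:low} and $w\ge0$. Let $x_0\in F_0$ and $z_0\in L_0$. Then $u(x_0+\cdot)=1$ on $F_1$, so $u_1\le u(x_0+\cdot)$ by the domination principle. Hence $w_1(z_1)\le w(x_0+x_1,y_1)\le w(z_0+z_1)$, and \eqref{eq:low} with $i=0$ gives the claim. The fourth case is symmetric to the third.

(b) Off $S_0\cup S_1$ we have $y_i>\ve^2/8$ and $u_i(x_i)>c_0/2$, and the latter bounds $x_i$. By \eqref{eq:sublin}, $y$ is bounded where $\Psi_{c_0}>0$.

(c) Here $x_i\notin F_i$ and $y_i>0$. Let $H_i$ be the Hessian of $w_i(z_i)-\ve\sqrt{y_i}$, $i=0,1$, and let $H_2=-D^2w(z_0+z_1)$. By Lemma~\ref{lem:harm}, $\tr H_i=\ve y_i^{-3/2}/4>0$ for $i=0,1$, and $\tr H_2\ge0$. Lemma~\ref{lem:alg} applies.
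\end{proof}

\begin{proposition}\label{prop:pass}
No component of $\{\Psi_{c_0}>0\}$ meets both $S_0$ and $S_1$.
\end{proposition}

\begin{proof}
We call $c$ \emph{linked} if some path in $\{\Psi_c>0\}$ joins $S_0$ to $S_1$. Components of open subsets of $X$ are path-connected, so we must show that $c_0$ is not linked. Suppose it is. Paths are compact, so the linked numbers form an open half-line $(-\infty,c^*)$. Here $c_0<c^*\le1$, because $w_i(z_i)\le y_i$.

Let $c_0<c<c^*$ and take a path from $S_0$ to $S_1$ in $\{\Psi_c>0\}$. By Lemma~\ref{lem:three}(a) it avoids $S_0\cap S_1$. We stop it at its first visit to $S_1$ and start it at the last earlier visit to $S_0$. The shortened path lies in $Z$. Along a sequence $c\uparrow c^*$, the images of these paths converge in the Hausdorff metric to a compact connected set $\Sigma\subset Z$. This set meets $S_0$ and $S_1$, and $\Psi_{c^*}\ge0$ on it. Since $y>0$ on $Z$, we have $\Psi_{c_0}>0$ on $\Sigma$, so $\Sigma$ avoids $S_0\cap S_1$.

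Write $\Psi=\Psi_{c^*}$ and $\Omega=\{\Psi>0\}$. Let $\Omega_0$ be the union of the components of $\Omega$ that meet $S_0$, and let $\Omega_1=\Omega\setminus\Omega_0$. As $c^*$ is not linked, the components that meet $S_1$ lie in $\Omega_1$. We claim that
\begin{equation}\label{eq:claim}
\text{each }\zeta\in\Sigma\text{ lies in exactly one of }\overline{\Omega}_0,\overline{\Omega}_1,\text{ and it lies in }\overline{\Omega}_i\text{ if }\zeta\in S_i.
\end{equation}
This splits $\Sigma$ into two disjoint nonempty closed sets, which is the desired contradiction. The claim is clear if $\Psi(\zeta)>0$, so let $\Psi(\zeta)=0$.

\emph{Case 1: $\zeta\notin S_0\cup S_1$.} Then \eqref{eq:claim} follows from Lemma~\ref{lem:three}(c) and Lemma~\ref{lem:local}.

\emph{Case 2: $z_1\in L_1$.} If $\zeta'$ is close to $\zeta$, then $z_1'\in L_1'$ and $y_1'>0$. We decrease $y_1'$ to zero, keeping the other coordinates fixed, and arrive in $S_0$. By \eqref{eq:low}, the inequality $c^*>c_0$ and the monotonicity of $w$, the function $\Psi$ strictly increases along the way. Taking $\zeta'=\zeta$ we get $\zeta\in\overline{\Omega}_0$. Taking $\zeta'\in\Omega$ we get $\zeta'\in\Omega_0$, so $\zeta\notin\overline{\Omega}_1$.

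\emph{Case 3: $x_0\in F_0$.} Then $x_1\notin F_1$, because $\zeta\notin S_1$. Near $\zeta$, the second derivatives of $\Psi$ in $z_1$ exist and are continuous in all variables, and $\Delta_{z_1}\Psi>0$ by Lemma~\ref{lem:harm}. So there are $r,\kappa>0$ and a unit vector $e$ with zero $z_0$-component such that $\partial_e^2\Psi\ge2\kappa$ on $B(\zeta,2r)$. For $\zeta'\in B(\zeta,r)$ we choose the sign of $e$ so that $\partial_e\Psi(\zeta')\ge0$. Then
\[
\Psi(\zeta'+te)\ge\Psi(\zeta')+\kappa t^2,\qquad0\le t\le r.
\]
Since $\zeta+te\in S_0$, taking $\zeta'=\zeta$ gives $\zeta\in\overline{\Omega}_0$. If $\zeta'\in\Omega$, then the segment from $\zeta'$ to $\zeta'+re$ lies in $\Omega$, and $\Psi(\zeta'+re)\ge\kappa r^2$. If $\zeta'$ is also close enough to $\zeta$, then by uniform continuity the segment from $\zeta'+re$ to $\zeta+re\in S_0$ lies in $\Omega$. Thus $\zeta'\in\Omega_0$, and $\zeta\notin\overline{\Omega}_1$.

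Cases 2 and 3 cover $\zeta\in S_0$. For $\zeta\in S_1$ the same reasoning shows that $\zeta\in\overline\Omega$ and that all nearby points of $\Omega$ lie in components meeting $S_1$. This proves \eqref{eq:claim}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sum}}\label{sec:sum}

Suppose that $m>0$. We pick $c_0\in(m_1,m)$ and points $x_0,x_1$ with
\[
\min\{u_0(x_0),u_1(x_1)\}>u(x_0+x_1)+c_0.
\]
By \eqref{eq:ends} there is $y>0$ such that
\[
\gamma:=\min_{i=0,1}\frac{w_i(x_i,y)}y-u(x_0+x_1)-c_0>0.
\]
Consider the segment in $X$ on which $x_0,x_1$ are fixed and $y_0+y_1=y$. On this segment $w_i(x_i,y_i)\ge y_iw_i(x_i,y)/y$ and $w(z_0+z_1)\le y\,u(x_0+x_1)$. Therefore
\[
\Psi_{c_0}\ge\gamma y-2\ve\sqrt y>0
\]
there, provided $\ve$ is small. The end with $y_1=0$ lies in $S_0$, and the end with $y_0=0$ lies in $S_1$. This contradicts Proposition~\ref{prop:pass}. Hence $m=0$ for every $\delta>0$, and the theorem follows from \eqref{eq:limit}. \qed

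\subsection{Proof of Theorem~\ref{thm:convex}}\label{sec:convex}

Let $a,b\in\Rd$ and $0<s<1$. Since $(1-s)K+sK=K$, Theorem~\ref{thm:sum} and scaling give
\[
u_K((1-s)a+sb)\ge\min\{u_{(1-s)K}((1-s)a),\,u_{sK}(sb)\}=\min\{u_K(a),u_K(b)\}.
\]
So the sets $\{u_K>t\}$ are convex. If $x\notin K$, there is a vector $e$ with $e\cdot(x-\xi)>0$ for all $\xi\in K$. Differentiating the kernel we get $\partial_eu_K(x)<0$, so $\nabla u_K(x)\neq0$. For the curvature we study the lift $w_K$ of $G\mu_K$.

\begin{lemma}\label{lem:sign}
In $K^c\times(0,\infty)$ the matrix $D^2w_K$ has at most one positive eigenvalue.
\end{lemma}

\begin{proof}
Suppose that $D^2w_K(z)$ is positive definite on a plane. For a small circle $E$ in this plane, centered at the origin,
\[
\min_{p\in E}\,[w_K(z+p)+w_K(z-p)]>2w_K(z).
\]
We use \eqref{eq:approx} with $K_0=K_1=K$. By \eqref{eq:limit}, \eqref{eq:rep} and scaling, $w_0=w_1\ge w_K$ on $\Rd\times[0,\infty)$, and $w(2z)\to2w_K(z)$ as $\delta\to0$. We have shown that $m=m_1=0$, so every $c_0>0$ is allowed. For small $\delta$, $c_0$ and $\ve$, the circle $\{(z+p,z-p):p\in E\}$ therefore lies in a component $\Omega'$ of $\{\Psi_{c_0}>0\}$.

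The map $(z_0,z_1)\mapsto(z_1,z_0)$ preserves $\Psi_{c_0}$ and the circle, hence also $\Omega'$, and it exchanges $S_0$ and $S_1$. By Proposition~\ref{prop:pass}, $\Omega'$ meets neither of these sets. Thus $\Omega'\subset Z$. Since $\Psi_{c_0}=0$ on $\partial\Omega'$, the function $\Psi_{c_0}$ attains a local maximum in $\Omega'$, contrary to Lemma~\ref{lem:three}(c).
\end{proof}

The next lemma is a boundary version of the theorem of Gleason and Wolff \cite{GW}. A direct proof appears in Section~\ref{sec:tech}. We identify $\Rd$ with $\Rd\times\{0\}$.

\begin{lemma}\label{lem:hopf}
Let $h$ be harmonic near a closed ball $B\subset\R^{d+1}$ centered at $(x^*,0)$, and let $B^+$ be the open upper half of $B$. Assume that $D^2h$ has at most one positive eigenvalue in $B^+$, and that $D^2h[f]>0$ on $B$ for a fixed $f\in\R^{d+1}\setminus\Rd$. Put
\[
\Lambda(z)=\max_{e\in\Sd}\ \min_{t\in\R}\ D^2h(z)[e+tf].
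\]
Then either $\det D^2h=0$ throughout $B^+$, or $\Lambda(x^*,y)\le-cy$ for some $c>0$ and all small $y>0$.
\end{lemma}

Suppose that $x^*\notin K$, $e\in\Sd$, $e\cdot\nabla u_K(x^*)=0$ and $D^2u_K(x^*)[e]\ge0$. The function $w_K$ is harmonic in $K^c\times\R$ and odd in $y$, and $\partial_yw_K(x,0)=u_K(x)$. Hence
\begin{equation}\label{eq:hess}
D^2w_K(x,y)=\begin{pmatrix}yD^2u_K(x)+O(y^3)&\nabla u_K(x)+O(y^2)\\ \nabla u_K(x)^T+O(y^2)&O(y)\end{pmatrix},\qquad x\notin K,\ y\to0.
\end{equation}
For $f=(\nabla u_K(x^*),1)$ we get $D^2w_K(x^*,0)[f]=2|\nabla u_K(x^*)|^2>0$, so Lemma~\ref{lem:hopf} applies to $w_K$ in a small ball. With $H=D^2w_K(x^*,y)$, formula \eqref{eq:hess} gives
\[
\Lambda(x^*,y)\ge H[e]-\frac{H(e,f)^2}{H[f]}\ge-Cy^2
\]
for small $y>0$. Therefore $\det D^2w_K$ vanishes on an open set. By analyticity it vanishes on the connected set $K^c\times\R$. Dividing by $y^{d-1}$ and letting $y\to0$ in \eqref{eq:hess}, we obtain
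\[
\det\begin{pmatrix}D^2u_K&\nabla u_K\\ \nabla u_K^T&0\end{pmatrix}=0\qquad\text{on }K^c.
\]
On the other hand, $r^{d-\alpha}u_K(rx)\to(\Capa K)|x|^{\alpha-d}$ in $C^2$ near $\Sd$ as $r\to\infty$. The corresponding determinant of the limit is nonzero, since its gradient does not vanish and its level surfaces are spheres. This contradiction completes the proof. \qed

\section{Technical details}\label{sec:tech}

It remains to prove four lemmas of Section~\ref{sec:main} and to derive the consequences stated in the introduction.

\subsection{Proof of Lemma~\ref{lem:harm}}

Differentiating the kernel, we find that for $t>0$,
\[
\Delta_xV+V_{tt}+\frac{1-\alpha}tV_t=0,\qquad V_t\le0,\qquad|tV_t|+|t^2V_{tt}|\le CV.
\]
For $x\notin\supp\mu$ the function $V$ is smooth across $t=0$ and even in $t$, so $w$ is smooth for such $x$ and all real $y$. If $\mu$ has a smooth density, then derivatives in $x$ can be put on the density, and $t^l\partial_t^lD_x^kV$ is bounded for $k+l\le2$. In either case we may differentiate \eqref{eq:lift} twice under the integral for $y>0$. With $V$ evaluated at $(x,y\tau)$, we get
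\begin{align*}
\Delta w(x,y)&=\int_0^1\big[y\Delta_xV+2\tau V_t+y\tau^2V_{tt}\big]j(\tau)\,d\tau\\
&=-\int_0^1\Big[(1-\tau^2)yV_{tt}+\Big(\frac{1-\alpha}\tau-2\tau\Big)V_t\Big]j(\tau)\,d\tau.
\end{align*}
The function $J(\tau)=(1-\tau^2)j(\tau)$ satisfies $J(1)=0$ and $J'(\tau)=\big(\frac{1-\alpha}\tau-2\tau\big)j(\tau)$. So the last integrand is the derivative of $J(\tau)V_t(x,y\tau)$, and
\[
\Delta w(x,y)=\lim_{\tau\to0^+}J(\tau)V_t(x,y\tau)\le0.
\]
If $x\notin\supp\mu$, then $V_t=O(t)$, so $J(\tau)V_t(x,y\tau)=O(\tau^{2-\alpha})$ and $\Delta w(x,y)=0$. For $y\le0$ the equation follows by oddness and continuity. \qed

\subsection{Proof of Lemma~\ref{lem:rep}}

Let $P_t$ be the probability density on $\Rd$ proportional to $t^\alpha(|\xi|^2+t^2)^{-(d+\alpha)/2}$. We use the classical identity
\[
\int_\Rd|x+\xi|^{\alpha-d}P_t(\xi)\,d\xi=(|x|^2+t^2)^{(\alpha-d)/2},
\]
see \cite{Li} or \cite[Section~2]{CS}. It gives $V(x,t)=\int v(x+\xi)P_t(\xi)\,d\xi$. In polar coordinates \eqref{eq:lift} becomes
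\begin{equation}\label{eq:polar}
w(x,y)=y\int_0^\infty\int_\Sd v(x+yr\theta)\,\sigma(d\theta)\,g(r)\,dr,
\end{equation}
where $g$ is the probability density
\begin{align*}
g(r)&=Cr^{d-1}\int_0^1\frac{\tau(1-\tau^2)^{(\alpha-1)/2}}{(r^2+\tau^2)^{(d+\alpha)/2}}\,d\tau
=Cr^{1-\alpha}\int_0^{1/r}\frac{s(1-r^2s^2)^{(\alpha-1)/2}}{(1+s^2)^{(d+\alpha)/2}}\,ds.
\end{align*}
Since $\alpha\ge1$, the factor $r^{1-\alpha}$, the last integrand and the upper limit are all nonincreasing in $r$. Thus $g$ is continuous and decreases to zero, and $g(r)=\nu((r,\infty))$ for a measure $\nu\ge0$. Fubini's theorem gives $\int a\,\nu(da)=\int g(r)\,dr=1$ and turns \eqref{eq:polar} into \eqref{eq:rep}. \qed

\subsection{Proof of Lemma~\ref{lem:local}}

We define a connected set $E$ of unit vectors and a radius $r>0$. If $\nabla\Phi(\zeta)\ne0$, we take $E=\{e\}$, where $\partial_e\Phi>0$ on $B(\zeta,2r)$. If $\nabla\Phi(\zeta)=0$, we take for $E$ the unit circle of a plane on which $D^2\Phi$ is positive definite throughout $B(\zeta,2r)$.

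In both cases $\Phi(\zeta+te)>0$ for $e\in E$ and $0<t\le r$, which proves the first assertion. For some $\varrho\in(0,r)$, the function $\Phi$ is positive on the $\varrho$-neighborhood $W$ of $\zeta+rE$, and $W$ is connected. Let $|\zeta'-\zeta|<\varrho$ and $\Phi(\zeta')>0$. There is $e\in E$ with $\partial_e\Phi(\zeta')\ge0$. Then $\Phi(\zeta'+te)$ is nondecreasing for $0\le t\le r$, in the second case by convexity. So $\zeta'$ is joined to $\zeta'+re\in W$ within $\{\Phi>0\}$. \qed

\subsection{Proof of Lemma~\ref{lem:hopf}}

Write $H_z=D^2h(z)$ and
\[
N_z[a]=\min_{t\in\R}H_z[a+tf]=H_z[a]-\frac{H_z(a,f)^2}{H_z[f]}.
\]
The function $\Lambda$ is the largest eigenvalue of the form $N_z$ on $\Rd$, and it is continuous on $B$. If $N_z[a]>0$, then $H_z$ is positive definite on the plane spanned by $a$ and $f$. Hence $N_z\le0$ for $z\in B^+$, and $\Lambda\le0$ on $\overline{B^+}$. We claim that for each $z\in B^+$ there is a smooth function $\psi\le\Lambda$, defined near $z$, such that
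\begin{equation}\label{eq:support}
\psi(z)=\Lambda(z),\qquad\Delta\psi(z)\ge-C\big(|\psi(z)|+|\nabla\psi(z)|\big),
\end{equation}
with $C$ independent of $z$.

Let $e$ and $t$ realize $\Lambda(z)$, and put $a=e+tf$. Then $H_z(a,f)=0$ and $H_z[a]=\Lambda(z)$. The matrix $A=D^2(\partial_ah)(z)$ is symmetric and traceless. Let $q=H_zf$, and let $\Pi$ be a plane containing $q$ and $Af$. Let $R$ be a rotation by a right angle on $\Pi$, extended by zero on $\Pi^\perp$. We choose $b,\omega\in\R$ so that $T=bI+\omega R$ satisfies $T^Tq=-Af$. Since $H_z[f]$ is bounded below on $B$, so is $|q|$, and $a$, $A$ and $T$ are bounded uniformly in $z$.

For small $p\in\R^{d+1}$ put $\Phi(p)=N_{z+p}[a+Tp]$. By the choice of $T$,
\[
H_{z+p}(a+Tp,f)=p\cdot(Af+T^Tq)+O(|p|^2)=O(|p|^2).
\]
Hence $\Phi(p)=H_{z+p}[a+Tp]+O(|p|^4)$. As $\partial_a^2h$ is harmonic, we obtain
\[
\Delta\Phi(0)=4\tr(AT)+2\tr(H_zTT^T).
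\]
The first trace vanishes, because $A$ is symmetric and traceless and $R$ is antisymmetric. Next, $TT^T$ is $b^2I$ plus $\omega^2$ times the orthogonal projection on $\Pi$. Since $\tr H_z=0$, the second trace is $-\omega^2$ times the trace of $H_z$ on $\Pi^\perp$. On $\Pi^\perp\subset q^\perp$ the form $H_z$ equals $N_z\le0$. Therefore $\Delta\Phi(0)\ge0$.

Let $e(p)$ be the projection of $a+Tp$ on $\Rd$ along $f$. It is affine in $p$, with bounded coefficients, and $e(0)=e$. We put
\[
\psi(z+p)=\frac{\Phi(p)}{|e(p)|^2}=\frac{N_{z+p}[e(p)]}{|e(p)|^2}\le\Lambda(z+p).
\]
Expanding the Laplacian of $\Phi(p)=\psi(z+p)|e(p)|^2$ at $p=0$ gives \eqref{eq:support}.

We conclude with Hopf's barrier, applied to minorants as in \cite{Ca}. Let $\Lambda<0$ in an open ball $B(z',r)\subset B^+$, and put $\varphi(z)=\exp(-k|z-z'|^2)-\exp(-kr^2)$. For large $k$ we have $\Delta\varphi>C(\varphi+|\nabla\varphi|)$ in the annulus $r/2\le|z-z'|\le r$. For small $\eta>0$ we have $\Lambda+\eta\varphi\le0$ on its boundary. At a positive interior maximum of $\Lambda+\eta\varphi$, the function $\psi+\eta\varphi$ would also have a local maximum. Then $|\psi|<\eta\varphi$, $|\nabla\psi|=\eta|\nabla\varphi|$ and $\Delta\psi\le-\eta\Delta\varphi$ there, contrary to \eqref{eq:support}. Thus
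\begin{equation}\label{eq:barrier}
\Lambda\le-\eta\varphi\qquad\text{in the annulus}.
\end{equation}

If $\Lambda$ vanishes somewhere but not everywhere in $B^+$, we can choose the ball so that its boundary contains a zero $z\in B^+$ of $\Lambda$. The minorant $\psi$ at $z$ has a local maximum at $z$, so $\nabla\psi(z)=0$, which contradicts \eqref{eq:barrier}. If $\Lambda=0$ throughout $B^+$, then the Schur complement $N_z$ is singular on $\Rd$, so $\det H_z=0$ in $B^+$. If $\Lambda<0$ throughout $B^+$, then \eqref{eq:barrier} for a ball tangent to $\Rd$ at $(x^*,0)$ gives $\Lambda(x^*,y)\le-cy$. \qed

\subsection{Proof of \eqref{eq:BM} and Corollary~\ref{cor}}\label{sec:cor}

Here $0<\alpha<2$ again. If one of the capacities on the right of \eqref{eq:BM} is zero, the inequality follows from monotonicity and translation invariance. Otherwise let $a_i=(\Capa K_i)^{1/(d-\alpha)}$, fix $e\in\Sd$, and take $x_i=ra_ie$ in Theorem~\ref{thm:sum}. Since $|x|^{d-\alpha}u_K(x)\to\Capa K$ at infinity, multiplying by $r^{d-\alpha}$ and letting $r\to\infty$ gives $\Capa(K_0+K_1)(a_0+a_1)^{\alpha-d}\ge1$. This is \eqref{eq:BM}.

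To prove (i), recall that $\mu_K$ is a positive multiple of $-\Delta^{\alpha/2}u_K$ in the sense of distributions. Since $u_K=1$ on $K$, in the interior of $K$ the measure has the density
\[
\rho(x)=c\int_\Rd\frac{1-u_K(\xi)}{|x-\xi|^{d+\alpha}}\,d\xi=c\int_0^1\int_{\{u_K\le t\}}\frac{d\xi}{|x-\xi|^{d+\alpha}}\,dt.
\]
Let $r_t(x,\theta)=\sup\{r:u_K(x+r\theta)>t\}$. The set $\{u_K>t\}$ is bounded, convex and contains $K$. Hence $r_t(\cdot,\theta)$ is positive and concave in the interior of $K$, and
\[
\rho(x)=c'\int_0^1\int_\Sd r_t(x,\theta)^{-\alpha}\,\sigma(d\theta)\,dt.
\]
By Minkowski's inequality with the negative exponent $-\alpha$, the function $\rho^{-1/\alpha}$ is concave.

To prove (ii), let $K=C\cap\overline{B(0,1)}$ and $v=1-u_K$. The functions $v$ and $M$ are nonnegative and continuous. They vanish on $C\cap B(0,1)$ and are positive and $\alpha$-harmonic in the rest of $B(0,1)$. The boundary of $C$ is Lipschitz, so by the boundary Harnack principle \cite[Theorem~1 and Lemma~16]{Bo} the ratio $v/M$ has a limit $\ell\in(0,\infty)$ at the vertex. Consequently,
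\[
\lim_{r\to0^+}r^{-\beta}v(rx)=\ell M(x),\qquad x\in\Rd.
\]
By Theorem~\ref{thm:convex}, $v$ is quasi-convex, and hence so is $M$. Thus $M^{1/\beta}$ is the Minkowski functional of the convex set $\{M\le1\}$, and it is convex. \qed

\end{document}
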